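\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bM}{\bar M}

\begin{document}
\title{Nonlinear instability of shear flows with multiple embedded eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Euler equation near a monotone shear flow with one inflection point, at its neutral wave number. Such a flow has no unstable eigenvalue. We prove that it is nonlinearly unstable whenever the embedded eigenvalue of the Rayleigh operator is multiple. Smooth perturbations of size $\ve$ reach a fixed size in the energy norm at a time asymptotic to a constant times $\ve^{-3/7}$, or $\ve^{-1/2}$ for more degenerate profiles. In the first case the growth is driven by a nonlinear critical layer. For odd profiles and isovortical perturbations, the flow is nonlinearly stable if and only if the eigenvalue is simple.
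\end{abstract}

\maketitle

\section{Introduction}
Let $\T=\R/2\pi\mathbb Z$. The motion of an ideal fluid on $\T\times\R$ is described by
\begin{equation}\label{euler}
\pa_t\Omega+V\cdot\na\Omega=0,\qquad \Omega=\pa_xV_2-\pa_yV_1,\qquad \na\cdot V=0 .
\end{equation}
Near a shear flow we write $V=(b(y),0)+u$ and $\Omega=-b'+\omega$, with $u\to0$ as $|y|\to\infty$. Then
\begin{equation}\label{pert}
\pa_t\omega+b\,\pa_x\omega-b''u_2+u\cdot\na\omega=0 .
\end{equation}
On the $k$-th Fourier mode the linear part of \eqref{pert} is $\pa_t+ik\mathcal R_{b,k}$, where
\[
\mathcal R_{b,k}=b-b''(\pa_y^2-k^2)^{-1}
\]
is the Rayleigh operator. The flow is called neutral if these operators have an embedded real eigenvalue and no non-real one. We ask whether a neutral flow is stable for the full equation \eqref{euler}.

\subsection{Backgrounds}
An unstable eigenvalue leads to nonlinear instability \cite{Gre,BGS,Lin04}. For monotone flows with no eigenvalue at all, one has linear inviscid damping \cite{WZZ} and, under further assumptions, nonlinear damping in Gevrey classes \cite{BM,IJ,MZ}. Derivatives of the vorticity may grow even near stable flows \cite{DEJ}, but this does not say that the velocity moves away from the steady state.

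Neutral flows lie between these two regimes. They mark the onset of linear instability \cite{Lin03,LZ}, and linear damping near the neutral flow $\tanh y$ was studied in \cite{RZ}. Li, Ren, Wang and Zhang \cite{LRWZ} showed that an embedded eigenvalue by itself makes the linearized equation unstable. A simple eigenvalue allows arbitrarily large amplification of the vorticity, and a multiple one produces solutions growing like $t$. Growth of this kind does not settle the nonlinear problem. The nonlinear terms become important while the solution is still small, and they may either stop the growth or accelerate it.

The same question has been answered for degenerate solitary waves by reducing to a finite-dimensional equation \cite{CCP,Mae}. For shear flows there is an additional obstacle. The neutral wave traps fluid in a chain of cat's eyes, where the motion is fully nonlinear at every amplitude. This nonlinear critical layer has been studied by formal asymptotics \cite{BB,CS}, as has its analogue in plasmas \cite{Dew,DY}.

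\subsection{Main results}
We work with the following class of flows.

\begin{assumption}\label{ass}
The profile $b$ is smooth, $b(0)=0$, and the following hold.
\begin{itemize}
\item (Monotone) $c_m\le b'\le c_m^{-1}$ for some $c_m>0$, and $b''$ is a Schwartz function.
\item (One inflection point) $y\,b''(y)\le0$ for all $y$.
\item (Neutral) $0$ is an eigenvalue of $\mathcal R_{b,1}$ in $L^2(\R)$.
\end{itemize}
\end{assumption}

Rescaling time, we take $b'(0)=1$. Put
\[
K=-b''/b\ge0,\qquad L=-\pa_y^2+1-K .
\]
The eigenfunction is $-K\phi$, where $L\phi=0$. By Lemma \ref{lem-mode} we may take $\phi>0$ and $\phi(0)=1$, and no $\mathcal R_{b,k}$ with integer $k\ne0$ has a non-real eigenvalue. We call the eigenvalue \emph{multiple} if it has an associated function, that is, if $-K\phi$ lies in the range of $\mathcal R_{b,1}$. Otherwise it is \emph{simple}. The flows of \cite[Theorem 1.3]{LRWZ} have such a function. Multiplicity is equivalent to
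\begin{equation}\label{mult}
b'''(0)=0\qquad\text{and}\qquad\int_\R\frac{K\phi^2}{b}\,dy=0 .
\end{equation}
For odd $b$ the second condition follows from the first. When \eqref{mult} holds we set
\[
\gamma=\tfrac74\quad\text{if }b^{(5)}(0)\neq0\ \ \text{(Case I)},\qquad
\gamma=2\quad\text{if }b^{(5)}(0)=0\ \ \text{(Case II)}.
\]

An initial vorticity is \emph{isovortical} if it equals $(-b')\circ\Xi^{-1}$ for a compactly supported Hamiltonian diffeomorphism $\Xi$. For real $h\in C_c^\infty(\T\times\R)$, let $\Xi_\ve$ be the flow of $(-\pa_yh,\pa_xh)$ at time $\ve$, and put
\begin{equation}\label{data}
\Omega_{\rm in}=(-b')\circ\Xi_\ve^{-1},\qquad p=\frac1\pi\iint K\phi\,h\,e^{-ix}\,dxdy .
\end{equation}
This perturbation is $O(\ve)$ in every Sobolev norm.

\begin{theorem}\label{thm1}
Let $b$ satisfy Assumption \ref{ass} and let the embedded eigenvalue be multiple. Then the shear flow is nonlinearly unstable. More precisely, there are constants $\mu,\nu>0$, depending only on $b$, with the following property. Fix $h$ with $p\neq0$, and fix a sufficiently small $\delta>0$. For all small $\ve>0$, the solution of \eqref{euler} with data \eqref{data} satisfies
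\[
\|V_2(T_\ve)\|_{L^2(\T\times\R)}=\delta
\]
at a finite first time $T_\ve$, and
\begin{equation}\label{time}
\lim_{\ve\to0}\ve^{1-\frac1\gamma}\,T_\ve=\int_0^\infty\Big(\frac{|p|^2}{\mu^2}+\frac{\nu}{\gamma\mu}A^{2\gamma}\Big)^{-\frac12}dA .
\end{equation}
\end{theorem}

\begin{remark}
Since $V_2$ vanishes for every shear flow, the solution moves a fixed distance away from all of them. The $L^2$ and $L^\infty$ norms of $\omega(T_\ve)$ are also bounded below by a multiple of $\delta$. The escape time is of order $\ve^{-3/7}$ in Case I and $\ve^{-1/2}$ in Case II. Both are much shorter than the time $\ve^{-1}$ suggested by linear growth.

No symmetry or nondegeneracy of $b$ is assumed, and no coefficient has to be checked. The theorem applies to the real-analytic flow constructed in the appendix of \cite{LRWZ}; see Appendix \ref{app}.
\end{remark}

\begin{corol}\label{cor}
Under the assumptions of Theorem \ref{thm1}, equation \eqref{euler} has a weak solution with bounded vorticity on $-\infty<t\le0$ such that $V_2(0)\not\equiv0$ and
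\[
\|\omega(t)\|_{L^2}+\|u(t)\|_{L^2}\le C(1+|t|)^{-\frac1{\gamma-1}} .
\]
\end{corol}

The multiplicity cannot be dropped. Let $B(y)=\int_0^yb$.

\begin{theorem}\label{thm2}
Let $b$ be odd and satisfy Assumption \ref{ass}, and let the embedded eigenvalue be simple. For isovortical data put
\[
\mathcal E=\Big|\iint B\,\omega_{\rm in}\,dxdy\Big|+\|u_{\rm in}\|_{L^2}^2 .
\]
If $\mathcal E$ is small enough, then $\|\omega(t)\|_{L^2}+\|u(t)\|_{L^2}\le C\mathcal E^{2/5}$ for all $t$.
\end{theorem}

\begin{remark}
For the data \eqref{data} one has $\mathcal E=O(\ve^2)$. Hence an odd flow satisfying Assumption \ref{ass} is nonlinearly stable under isovortical perturbations if and only if $b'''(0)\ne0$. Theorem \ref{thm2} is proved by Arnold's energy--Casimir method \cite{Arn}, in the dual form used in \cite{WG,LLZ}. We do not treat flows with several inflection points, nor simple eigenvalues of profiles that are not odd.
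\end{remark}

\subsection{Main ideas}
\subsubsection{Toy model}
Let $a(t)\in\mathbb C$ be the amplitude of the neutral wave. The Jordan block gives $\ddot a=0$ at the linear level. We show that the nonlinear motion is governed by
\begin{equation}\label{toy}
\mu\,\ddot a=\nu\,|a|^{2\gamma-2}a,\qquad a(0)\approx0,\qquad \mu\,\dot a(0)\approx\ve p .
\end{equation}
If $\nu$ were negative, the solution would stay small. Since $\nu$ is positive, it escapes at the time \eqref{time}. To justify \eqref{toy} we use conservation of energy to bound everything except the neutral wave by the power $\gamma$ of its size. We then identify the force by a compactness argument. No derivative of the vorticity is estimated.

\subsubsection{Case I}
The cat's eyes have width $|a|^{1/2}$ and turn over in time $|a|^{-1/2}$. The amplitude changes on the longer time $|a|^{-3/4}$. So the fluid in the critical layer keeps its pendulum action, as in Dewar's theory of adiabatic trapping \cite{Dew}. We prove this in a weak form that is insensitive to separatrix crossing, in the spirit of \cite{Bor}. The resulting force is a universal integral of elliptic functions. We find its sign from a contour integral and the differential equation for the action.

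\subsubsection{Case II}
Here the critical layer is negligible, and $\nu$ is a Landau coefficient in the sense of \cite{Stu}. It contains terms of both signs. A suitable trial function shows that their sum is positive for every profile in our class.

\subsection{Notations}
Double integrals are over $\T\times\R$ unless stated otherwise. For a real function $f$ we write $\langle f\rangle$ for its mean in $x$, and $f_k=\frac1\pi\int_\T fe^{-ikx}dx$ for $k=1,2$. The components of the vectors $u$ and $V$ keep their usual subscripts. The letter $w$ denotes a bounded, rapidly decreasing function of $y$ that may change from line to line. Implicit constants may depend on $b$, on $h$, and on the constant $C_0$ in \eqref{B1}, but never on $\ve$ or $t$.

\subsection{Organization}
Section \ref{s2} defines $\mu$ and $\nu$ and proves that they are positive. Section \ref{s3} contains the a priori estimates, and Section \ref{s4} derives \eqref{toy}. The main results are proved in Section \ref{s5}.

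\section{The neutral mode and the nonlinear coefficients}\label{s2}

\subsection{The neutral mode}
The following facts are classical; compare \cite{Lin03,LZ}.

\begin{lemma}\label{lem-mode}
The function $\phi$ has no zero, and $L\ge0$ with kernel spanned by $\phi$. No $\mathcal R_{b,k}$ with $|k|\ge1$ has a non-real eigenvalue.
\end{lemma}
\begin{proof}
We have $\mathcal R_{b,1}(\pa_y^2-1)=-bL$. Suppose $\phi(y_0)=0$, say with $y_0\ge0$. Integrating by parts,
\[
0=\int_{y_0}^\infty\phi\,L\phi=\int_{y_0}^\infty\big(b^2((\phi/b)')^2+\phi^2\big),
\]
which is impossible. Hence $\phi$ is the ground state of $L$.

If $c=c_r+ic_i$ is a non-real eigenvalue with stream function $f$, then
\[
\int|f'|^2+k^2|f|^2=\int\frac{Kb}{b-c}|f|^2 .
\]
The imaginary part gives $\int Kb|b-c|^{-2}|f|^2=0$. So the right side equals $\int K(1-|c|^2|b-c|^{-2})|f|^2$, which is less than $\int K|f|^2$. This contradicts $L\ge0$.
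\end{proof}

An associated function exists exactly when the equation
\begin{equation}\label{eta}
L\eta=K\phi/b
\end{equation}
has a solution in $H^2$. This gives \eqref{mult}. Until Section \ref{s-stab} we assume \eqref{mult} and fix a solution $\eta$. Both $\phi$ and $\eta$ are Schwartz functions. Define
\[
\mu=\int\Big(\frac{K\phi^2}{b^2}+\eta\,L\eta\Big)dy>0 .
\]
Since $K\ge0$ and $K(0)=0$, we have
\begin{equation}\label{Kexp}
K=\kappa y^2+O(|y|^{j+2}),\qquad \kappa=-b^{(5)}(0)/6 .
\end{equation}
Here $j=1$ and $\kappa>0$ in Case I, while $j=2$ and $\kappa=0$ in Case II. We set $\nu=\kappa\nu_{\rm I}$ in Case I and $\nu=\nu_{\rm II}$ in Case II, with the constants defined next.

\subsection{The coefficient in Case I}
Let
\[
\mathcal I(\xi)=\frac1{2\pi}\int_\T\sqrt{2(\xi+\cos x)_+}\,dx,\qquad W(\xi)=\mathcal I(\xi)^4-4\xi^2+1 .
\]
The set $\{Y^2/2-\cos x<\xi\}$ has area $4\pi\mathcal I(\xi)$. The derivative $\mathcal I'$ has a logarithmic singularity at $\xi=1$. As $\xi\to\infty$,
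\begin{equation}\label{Iexp}
\mathcal I(\xi)=\sqrt{2\xi}\,\big(1-\tfrac1{16}\xi^{-2}+O(\xi^{-4})\big),\qquad W(\xi)=O(\xi^{-2}).
\end{equation}

\begin{lemma}\label{lem-I}
The constant $\displaystyle\nu_{\rm I}=-\frac1{4\pi}\iint W\big(\tfrac12Y^2-\cos x\big)\cos x\,dxdY$ is positive.
\end{lemma}
\begin{proof}
The integral of $\cos x$ over $\{Y^2/2-\cos x<\xi\}$ has derivative $4\pi(\frac12\mathcal I-\xi\mathcal I')$ in $\xi$. Hence
\[
\nu_{\rm I}=-\int_{-1}^\infty W\,\big(\tfrac12\mathcal I-\xi\mathcal I'\big)\,d\xi .
\]
For $\operatorname{Im}\xi>0$ let $q=2(\xi+\cos x)$ and $Z(\xi)=\langle q^{1/2}\rangle$, with the principal branch. The boundary value of $Z$ on $\R$ is $\mathcal I+i\mathcal J$, where $\mathcal J(\xi)=\mathcal I(-\xi)$. The function
\[
\Phi=(Z^4-4\xi^2+1)\big(\tfrac12Z-\xi Z'\big)
\]
is holomorphic in the upper half-plane. It is $O(|\xi|^{-7/2})$ at infinity, by the expansion \eqref{Iexp} for $Z$, and has at most logarithmic singularities at $\pm1$. Therefore $\int_\R\Phi=0$.

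On $(-\infty,-1)$ the function $\Phi$ is purely imaginary. On $(1,\infty)$ it equals $W(\frac12\mathcal I-\xi\mathcal I')$. Put $D=\re Z^5-\mathcal I^5=5\mathcal I\mathcal J^4-10\mathcal I^3\mathcal J^2$, which vanishes at $\pm1$. Taking real parts gives
\[
\nu_{\rm I}=\int_{-1}^1\Big(\frac D2-\frac{\xi D'}5\Big)d\xi=\frac7{10}\int_{-1}^1D\,d\xi .
\]
After symmetrizing under $\xi\mapsto-\xi$ this becomes
\begin{equation}\label{nuI}
\nu_{\rm I}=\frac74\int_{-1}^1\mathcal I\mathcal J(\mathcal I+\mathcal J)(\mathcal I^2-3\mathcal I\mathcal J+\mathcal J^2)\,d\xi .
\end{equation}

Next, average in $x$ the identity
\[
\pa_x(q^{-1/2}\sin x)=\tfrac14q^{1/2}+(1-\xi^2)q^{-3/2}.
\]
This gives $4(1-\xi^2)Z''=Z$. So $\mathcal I$ and $\mathcal J$ solve this equation on $(-1,1)$, and two facts follow. First, $\mathcal I+\mathcal J$ is even and strictly convex. Second, $\mathcal I'\mathcal J-\mathcal I\mathcal J'$ is a positive constant $c_0$.

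The variable $\tau=\mathcal I/(\mathcal I+\mathcal J)$ increases from $0$ to $1$, with $\tau(-\xi)=1-\tau(\xi)$ and $d\tau=c_0(\mathcal I+\mathcal J)^{-2}d\xi$. Thus \eqref{nuI} reads
\[
\nu_{\rm I}=\frac7{4c_0}\int_0^1(\mathcal I+\mathcal J)^7\;\tau(1-\tau)\big(1-5\tau(1-\tau)\big)\,d\tau .
\]
The polynomial in $\tau$ has integral $\frac16-\frac5{30}=0$. It is negative for $|\tau-\frac12|<\frac1{2\sqrt5}$ and positive on the rest of $(0,1)$. The weight $(\mathcal I+\mathcal J)^7$ is strictly increasing in $|\tau-\frac12|$. Hence $\nu_{\rm I}>0$.
\end{proof}

\subsection{The coefficient in Case II}
Let $\Theta=\phi^2/b$ and $F=K'\Theta$. Since $K=O(y^4)$, all integrands below are smooth. Define
\begin{equation}\label{nuII}
8\nu_{\rm II}=\int F\,(L+3)^{-1}F\,dy+\int K\big(\Theta'^2+4\Theta^2-K\Theta^2\big)dy .
\end{equation}

\begin{lemma}\label{lem-II}
The constant $\nu_{\rm II}$ is positive.
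\end{lemma}
\begin{proof}
For real $f\in H^1$, the first term in \eqref{nuII} is at least
\[
2\int Ff-\int(f'^2+4f^2-Kf^2).
\]
Since $\int Ff=-\int K\Theta f'-\int K\Theta'f$, completing squares gives
\[
8\nu_{\rm II}\ge\int\Big(K(f-\Theta')^2+4K\Theta^2-(f'+K\Theta)^2-4f^2\Big).
\]
Choose $f=v'$, where $(4-\pa_y^2)v=K\Theta$. Then $f'+K\Theta=4v$, so
\[
8\nu_{\rm II}\ge4\int K\Theta^2-4E,\qquad E=\int(v'^2+4v^2)=\int K\Theta v>0 .
\]
Because $L\ge0$, we have $\int Kv^2<E$. By Cauchy--Schwarz, $E^2\le\int K\Theta^2\int Kv^2<E\int K\Theta^2$. Hence $E<\int K\Theta^2$.
\end{proof}

\section{A priori estimates}\label{s3}

\subsection{Labels and conserved quantities}
For isovortical data the solution is global and smooth by the classical theory. Let $r(t,x,y)$ be the function transported by $V$ with $r(0)=y\circ\Xi^{-1}$. Then
\[
\omega=b'(y)-b'(r).
\]
Since $\omega$ is bounded, so is $u_2$. Hence $y-r$ is bounded at each time, and $\omega$ decays rapidly in $y$. The flow preserves area and has no net flux across horizontal lines, so
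\begin{equation}\label{area}
\iint\Big(\int_r^yf(z)\,dz\Big)dxdy=0\qquad\text{for rapidly decreasing }f .
\end{equation}
We write
\[
\psi=\Delta^{-1}(\omega-\langle\omega\rangle),\qquad \bar u=\langle u_1\rangle,\qquad u=(\bar u-\pa_y\psi,\ \pa_x\psi),
\]
so that $\psi$ has zero mean in $x$ and $\bar u'=-\langle\omega\rangle$. We also put
\[
\sigma=B(y)-B(r),\qquad\zeta=\omega+K\psi,\qquad \Gamma=\int_r^yb(z)\big(b'(r)-b'(z)\big)dz .
\]

Along trajectories, $\Gamma$ has derivative $-b\,\omega u_2$. Moreover $\iint b\,\omega u_2=\iint b'u_1u_2=-\frac12\frac d{dt}\|u\|_{L^2}^2$. Thus
\begin{equation}\label{H}
\mathcal H=\iint\Gamma-\frac12\|u\|_{L^2}^2
=\iint(\Gamma+\psi\omega)+\frac12\|\na\psi\|_{L^2}^2-\pi\|\bar u\|_{L^2(\R)}^2
\end{equation}
is conserved. For the data \eqref{data}, $|\mathcal H|\lesssim\ve^2$.

For $f\in C_c^\infty(\R)$ we have $2\pi\int\bar uf'=\iint\omega f$. Subtract \eqref{area} for $b''f$ and integrate by parts in $z$. This gives
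\begin{equation}\label{mean}
2\pi\bar u(z)=\iint\big(\mathbf 1_{r<z<y}-\mathbf 1_{y<z<r}\big)\big(b'(z)-b'(r)\big)\,dxdy ,
\end{equation}
because both sides vanish at infinity. Finally, for a Schwartz function $f(y)$, equation \eqref{pert} gives
\begin{equation}\label{test}
\frac d{dt}\int\omega_kf=-ik\int b\,\zeta_kf+N_k(f),\qquad N_k(f)=\frac1\pi\iint\omega\,u\cdot\na(fe^{-ikx}).
\end{equation}

\subsection{Estimates for the remainder}
Define the amplitude by
\[
a(t)=\frac{\int K\phi\,\psi_1}{\int K\phi^2}=-\frac{\int\phi\,\omega_1}{\int K\phi^2},
\]
and decompose the solution as
\[
\psi_a=\re(a\phi e^{ix}),\qquad\tilde\psi=\psi-\psi_a,\qquad\tilde\omega=\omega+K\psi_a,\qquad\tilde u=u-\na^\perp\psi_a ,
\]
where $\na^\perp=(-\pa_y,\pa_x)$. Then $\int K\phi\,\tilde\psi_1=0$. Since $0$ is a simple isolated eigenvalue of $L\ge0$,
\begin{equation}\label{coer}
\|\na\psi\|_{L^2}^2-\iint K\psi^2=\|\na\tilde\psi\|_{L^2}^2-\iint K\tilde\psi^2\gtrsim\|\tilde\psi\|_{H^1}^2 .
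\end{equation}
For the data \eqref{data} we measure the size of the solution by
\[
M(t)=\max\Big\{\ve^{1/\gamma},\ \sup_{0\le t'\le t}|a(t')|\Big\}.
\]
Our main bootstrap hypothesis says that this size does not stall:
\begin{equation}\label{B1}
\int_0^tM^\gamma\,dt'\le C_0M(t).
\end{equation}

\begin{proposition}\label{prop-apriori}
Given $h$ and $C_0$, there are $\delta_0,R_0>0$ such that the following holds. If $M\le\delta_0$ and \eqref{B1} holds on $[0,T]$, then on $[0,T]$
\begin{align}
&|\dot a|+\|\tilde\psi\|_{H^1}+\|\tilde u\|_{L^2}+\|\tilde\omega\|_{L^2}+\big\||y|^{-j}\tilde\omega\big\|_{L^2(|y|\ge R_0\sqrt M)}\lesssim M^\gamma,\label{E1}\\
&\|\tilde\psi\|_{L^\infty}+\|\tilde u\|_{L^\infty}\lesssim M^{\gamma-\frac1{20}},\qquad|\omega|\le wM^{\frac9{10}},\label{E2}\\
&|\sigma|\lesssim M+|y|M^{\frac{19}{20}},\qquad\iint_{|y|\ge R_0\sqrt M}K(\sigma-\psi)^2\lesssim M^{\frac{27}{10}}.\label{E3}
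\end{align}
\end{proposition}
\begin{proof}
We assume in addition that
\begin{equation}\label{B2}
|\sigma|\le(1+|y|)M^{\frac9{10}},\qquad|\tilde\psi|\le M .
\end{equation}
This holds strictly at $t=0$, and \eqref{E2}, \eqref{E3} improve it when $\delta_0$ is small. By continuity it suffices to prove the estimates under \eqref{B2}.

\emph{Step 1: the regular set.} Let $y_*=C_*M^{9/20}$ with $C_*$ large, and let
\[
\mathcal O=\{ry>0,\ |\sigma|+|\psi|\le B(y)/2\}.
\]
For $|y|\ge y_*$ we have $|\sigma|+|\psi|\le B/2$, and in particular $r\ne0$. By connectedness, $r$ has the sign of $y$ there. So $\mathcal O$ contains $\{|y|\ge y_*\}$. Outside $\mathcal O$ we have $|y|+|r|\lesssim y_*$, and $|y-r|\lesssim y_*$ everywhere.

On each half-line define $g$ by $g(B(y))=K(y)$, and put $K_\flat=K'/b=g'(B)$. By \eqref{Kexp},
\[
0\le g\le w|y|^{2j},\qquad|g'|\le w|y|^{2j-2},\qquad|g''|\le w|y|^{j-2}.
\]
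On $\mathcal O$, with $B=B(y)$,
\begin{equation}\label{rep}
\omega=-\int_0^\sigma g(B-\tau)\,d\tau,\qquad\Gamma=\int_0^\sigma\tau\,g(B-\tau)\,d\tau .
\end{equation}
Split these integrals at $\tau=\psi$, and set
\[
\omega^{\rm e}=-\int_0^\psi g(B-\tau)\,d\tau,\qquad\omega^{\rm d}=\omega-\omega^{\rm e},\qquad\mathcal G=\int_\psi^\sigma(\tau-\psi)\,g(B-\tau)\,d\tau\ge0 .
\]
We use the elementary inequality $(\int_0^lf)^2\le2\sup f\int_0^l\tau f(\tau)\,d\tau$ for $f\ge0$. Together with Taylor's formula and $|\psi|\lesssim\min(M,y^2)$, it gives on $\mathcal O$
\begin{align}
&\Gamma+\psi\omega=\mathcal G-\tfrac12K\psi^2+\tfrac16K_\flat\psi^3+O(w|y|^{j-2}\psi^4),\label{out1}\\
&|\omega^{\rm d}|\le w|y|^j\mathcal G^{1/2},\qquad|\zeta|\le w|y|^j\mathcal G^{1/2}+w|y|^{2j-2}M^2,\label{out2}\\
&K(\sigma-\psi)^2\le2\mathcal G+wM^{27/10}.\label{out3}
\end{align}
The error term in \eqref{out1} has integral $O(M^4|\log M|)$ in Case I and $O(M^4)$ in Case II.

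Outside $\mathcal O$ we use $b''(z)=-\kappa z^3+O(|z|^{j+3})$ and $b(z)=z+O(z^5)$. These give
\[
\omega=\tfrac\kappa4(r^4-y^4)+O(y_*^{j+4}),\qquad\Gamma=\tfrac\kappa{24}(y^2-r^2)^2(y^2+2r^2)+O(y_*^{j+6}).
\]
Consequently
\[
\Gamma+\psi\omega+\tfrac12K\psi^2-\tfrac16K_\flat\psi^3
=\tfrac\kappa6\Big(\frac{y^2-r^2}2-\psi\Big)^2(y^2+2r^2-2\psi)+O(y_*^{j+6}).
\]
The main term can be negative only where $y^2+r^2\lesssim M$, and there it is $O(\kappa M^3)$. So the integral of the left side over the complement of $\mathcal O$ is at least
\[
-C\kappa M^{7/2}-Cy_*^{j+7}\ge-CM^{2\gamma}.
\]

\emph{Step 2: the mean flow.} In \eqref{mean}, the complement of $\mathcal O$ contributes $O(y_*^5)$, and only for $|z|\lesssim y_*$. On $\mathcal O$, let $r_*$ be the point on the same side as $y$ with $B(r_*)=B(y)-\psi$. Then $|r_*-y|\lesssim M/|y|$. Since $b'$ is monotone on each half-line, every $z$ between $r$ and $y$ satisfies
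\[
|b'(z)-b'(r)|\le|\omega^{\rm d}|+|\omega^{\rm e}|\,\mathbf 1_{\{z\text{ between }r_*\text{ and }y\}} .
\]
As $|\omega^{\rm e}|\le wy^2M$, we obtain
\[
|\bar u(z)|\lesssim w(z)M^2+\iint_{\mathcal O\cap\{|y-z|\le Cy_*\}}|\omega^{\rm d}| .
\]
By \eqref{out2} it follows that
\begin{equation}\label{ubar}
\|\bar u\|_{L^2}+\|\bar u\|_{L^\infty}\lesssim M^2+y_*^{1/2}\Big(\iint_{\mathcal O}\mathcal G\Big)^{1/2}.
\end{equation}

\emph{Step 3: the energy.} Since $\langle\psi_a^3\rangle=0$, we have $|\iint K_\flat\psi^3|\lesssim M^2\|\tilde\psi\|_{L^2}$. Insert this, Step 1, \eqref{ubar} and \eqref{coer} into \eqref{H}, and recall that $\ve^2\le M^{2\gamma}$. We get
\[
\|\tilde\psi\|_{H^1}^2+\iint_{\mathcal O}\mathcal G\lesssim M^{2\gamma}+M^2\|\tilde\psi\|_{L^2}+y_*\iint_{\mathcal O}\mathcal G .
\]
Hence the left side is $O(M^{2\gamma})$. By \eqref{ubar}, the $L^2$ and $L^\infty$ norms of $\bar u$ are $O(M^\gamma)$.

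Outside $\mathcal O$ we have $|\zeta|\lesssim y_*^4$. With \eqref{out2} this gives $\|\zeta\|_{L^2}\lesssim M^\gamma$, and the same bound holds for $\tilde\omega=\zeta-K\tilde\psi$. From \eqref{rep} and \eqref{B2} we get $|\omega|\le wM^{9/10}$. Now $\Delta\tilde\psi=\tilde\omega-\langle\tilde\omega\rangle$. Interpolation bounds this function by $CM^{\gamma-1/20}$ in $L^q$, for some $q>2$ close to $2$. Elliptic regularity then yields \eqref{E2}. Taking $f=\phi$ and $k=1$ in \eqref{test} gives $|\dot a|\lesssim M^\gamma$.

\emph{Step 4: the trajectories.} Let $H_a=B-\psi_a$, so that $V=(\pa_yH_a,-\pa_xH_a)+\tilde u$. Along a trajectory with height $y(t)$,
\[
\Big|\frac d{dt}H_a\Big|\lesssim M^\gamma+|y(t)|\,M^{\gamma-\frac1{20}} .
\]
By \eqref{B1}, $M^{-1/20}\lesssim(\int_0^tM^\gamma)^{-1/20}$. Hence $\int_0^tM^{\gamma-1/20}\lesssim M(t)^{19/20}$. Also $|y(t')|\le|y(t)|+Cy_*(t)$ for $t'\le t$. Since $B(r)$ is constant along the trajectory and $|\sigma|\lesssim\ve$ initially, the first bound in \eqref{E3} follows.

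That bound and connectedness show that $\mathcal O$ contains $\{|y|\ge R_0\sqrt M\}$ for $R_0$ large. The last bound in \eqref{E1} now follows from \eqref{out2}, and the last bound in \eqref{E3} from \eqref{out3}.
\end{proof}

\section{The amplitude equation}\label{s4}

Consider a sequence of solutions with $\ve=\ve_n\to0$, and times $t_n$ such that \eqref{B1} holds on $[0,t_n]$ and $\bM:=M(t_n)\to0$. We suppress the index $n$ in $\bM$. Introduce
\[
s=\bM^{\gamma-1}(t-t_n)\in[-S_n,0],\qquad\alpha_n(s)=\frac{a(t)}{\bM},\qquad m_n(s)=\frac{M(t)}{\bM}.
\]
By \eqref{E1}, $|\alpha_n'|\lesssim m_n^\gamma\le1$. Since $m_n$ is nondecreasing, \eqref{B1} gives
\begin{equation}\label{past}
m_n(s)^\gamma\le\frac{C_0}{|s|},\qquad\int_{-S_n}^sm_n^\gamma\le C_0m_n(s).
\end{equation}
Pass to a subsequence along which $S_n\to S$, $\ve_n\bM^{-\gamma}\to\lambda\in[0,1]$, and $\alpha_n\to\alpha$ locally uniformly. We assume $S>0$; the value $S=\infty$ is allowed. By \eqref{past}, $\lambda=0$ if $S=\infty$, and in all cases
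\[
m_n\to m=\max\Big\{\lambda^{1/\gamma},\ \sup_{s'\le s}|\alpha(s')|\Big\},\qquad m(0)=1 .
\]

\begin{proposition}\label{prop-ode}
The limit satisfies $\mu\alpha''=\nu|\alpha|^{2\gamma-2}\alpha$ on $(-S,0)$. As $s\downarrow-S$, we have $\alpha\to0$ and $\mu\alpha'\to\lambda p$.
\end{proposition}

The proof occupies the rest of this section. All limits as $n\to\infty$ are taken along further subsequences.

\subsection{Position and momentum of the wave}
Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For fixed $R\ge\max(R_0,1)$ put $\rho=R\bM^{1/2}$ and $\chi_\rho=\chi(y/\rho)$. Define
\[
f_P=(1-\chi_\rho)\frac\phi b,\qquad f_Q=(1-\chi_\rho)\Big(\frac\phi{b^2}+\frac\eta b\Big),
\]
\[
P=i\int\omega_1f_P,\qquad Q=-\frac1\mu\int\omega_1f_Q .
\]
Since $\zeta_1=-L\psi_1$, we have $\int\phi\zeta_1=0$, and $\int\eta\zeta_1=-\int K\phi\psi_1/b$ by \eqref{eta}. So \eqref{test} gives the exact identities
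\begin{align}
\dot P&=-\int\chi_\rho\,\phi\,\zeta_1+iN_1(f_P),\label{Pdot}\\
\mu\dot Q&=P-i\int\chi_\rho\Big(\frac{K\phi}b\psi_1+\eta\zeta_1\Big)-N_1(f_Q).\label{Qdot}
\end{align}

For $|y|\le2\rho$, \eqref{E3} gives $|r|\lesssim\rho$ and therefore $|\zeta|\lesssim\rho^{2j+2}$. The product $\psi_a\na^\perp\psi_a$ has no first harmonic, so
\begin{equation}\label{N1}
N_1(f)=\frac1\pi\iint(\tilde\omega\,u-K\psi_a\tilde u)\cdot\na(fe^{-ix}).
\end{equation}
For $f$ supported in $|y|\ge\rho$, Proposition \ref{prop-apriori} yields
\[
|N_1(f)|\lesssim\bM^{1+\gamma}\,\big\||y|^j\na(fe^{-ix})\big\|_{L^2}.
\]
For $f_P$ the last norm is $O(\rho^{-1/2})$ in Case I and $O(1)$ in Case II. For $f_Q$ it is $O(\rho^{-3/2})$ and $O(\rho^{-1/2})$, respectively. Thus, with constants independent of $R$,
\begin{equation}\label{Nbound}
|N_1(f_P)|\lesssim\begin{cases}R^{-1/2}\bM^{5/2}&\text{in Case I},\\ \bM^3&\text{in Case II},\end{cases}
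\qquad|N_1(f_Q)|\lesssim\bM^{\gamma+\frac14}.
\end{equation}

Now insert $\omega_1=-aK\phi+\tilde\omega_1$ into the definitions of $P$ and $Q$. By \eqref{mult}, $\int K\phi f_P=O(\rho^{2j})$. By \eqref{eta}, $\int K\phi f_Q=\mu+O(\rho)$. The terms with $\tilde\omega_1$ are estimated by \eqref{E1}. For $P_n=P/\bM^\gamma$ and $Q_n=Q/\bM$, viewed as functions of $s$, we conclude that
\begin{equation}\label{PQ}
Q_n=\alpha_n+O(\bM^{1/2}),\qquad\mu Q_n'=P_n+O(\bM^{1/4}),\qquad|P_n|+|P_n'|\lesssim1 ,
\end{equation}
with constants depending on $R$. Therefore $\alpha\in C^1$, and for each $R$
\begin{equation}\label{conv}
Q_n\to\alpha,\qquad Q_n'\to\alpha',\qquad P_n\to\mu\alpha'\qquad\text{locally uniformly}.
\end{equation}

At $t=0$ we have $\omega=\ve b''\pa_xh+O(\ve^2)$, with fixed compact support. So $a(0)=O(\ve)$ and $P(0)=\ve p+o(\ve)$. This gives the initial conditions when $S<\infty$. When $S=\infty$ they follow from \eqref{past} and $|\alpha'|\lesssim m^\gamma$. It remains to find the weak limit of $P_n'=\bM^{1-2\gamma}\dot P$.

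\subsection{Case I: the critical layer}
Put $Y=y/\bM^{1/2}$ and $q_n=r^4/\bM^2$. By \eqref{E3}, on bounded sets of $Y$,
\begin{equation}\label{qbound}
|q_n-Y^4|\lesssim m_n(s)+o(1).
\end{equation}
Let $q$ be a local weak-$*$ limit of $q_n$. For $\beta\in\mathbb C$ define the pendulum Hamiltonian and its action,
\[
H_\beta=\tfrac12Y^2-\re(\beta e^{ix}),\qquad I_\beta=\frac1{2\pi}\int_\T\sqrt{2\big(H_\beta(x,Y)+\re(\beta e^{ix'})\big)_+}\;dx' .
\]
Thus $I_0=|Y|$, and $I_\beta=|\beta|^{1/2}\mathcal I(H_\beta/|\beta|)$ for $\beta\ne0$. The set $\{I_\beta<c\}$ has area $4\pi c$.

\begin{lemma}\label{lem-adia}
For almost every $s$, the part of $q(s)$ that is even in $Y$ equals $I_{\alpha(s)}^4$.
\end{lemma}
\begin{proof}
Fix one value of $R$ in the definition of $Q_n$. The function $q_n$ is transported by $V$. By \eqref{E2} and \eqref{PQ}, in the variables $(s,x,Y)$ this reads
\begin{equation}\label{transp}
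\pa_sq_n+\bM^{-1/4}\big(\pa_YH_{Q_n},-\pa_xH_{Q_n}\big)\cdot\na q_n+\mathbf e_n\cdot\na q_n=0 ,
\end{equation}
where $\mathbf e_n$ is divergence free and is $O(\bM^{1/4})$ on bounded sets of $Y$. Multiply by $\bM^{1/4}$ and pass to the limit. We find that, for almost every $s$, $q(s)$ is constant on almost every orbit of $H_{\alpha(s)}$.

Let $\vartheta\in C_c^\infty([0,\infty))$ be constant near $0$, and put $G_\beta=\vartheta(I_\beta)$. For small $|\beta|$ this function is smooth in all variables. For $\beta\neq0$ its first derivatives have only a logarithmic singularity on the separatrix. Hence $\beta\mapsto G_\beta$ is continuous into $W^{1,1}$ and is $C^1$ into $L^1$. Since $G_\beta$ is a function of $H_\beta$, the large term in \eqref{transp} drops out when we test against $G_{Q_n}$:
\[
\frac d{ds}\iint q_nG_{Q_n}=\iint q_n\big(\pa_\beta G_{Q_n}[Q_n']+\mathbf e_n\cdot\na G_{Q_n}\big).
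\]
By \eqref{conv}, the right side converges weakly in $s$ to $\iint q\,\pa_\beta G_\alpha[\alpha']$.

This limit vanishes. Indeed, on the level set $H_\beta=\xi$,
\[
\pa_\beta I_\beta[\dot\beta]=\frac1{2\pi}\int\frac{\re\big(\dot\beta(e^{ix'}-e^{ix})\big)}{\sqrt{2(\xi+\re(\beta e^{ix'}))}}\,dx' ,
\]
where we integrate over the set on which the radicand is positive. The invariant measure on an orbit is $dx/\sqrt{2(\xi+\re(\beta e^{ix}))}$. By antisymmetry in $x$ and $x'$, the orbit average of $\pa_\beta I_\beta[\dot\beta]$ is zero.

Thus $\iint q\,G_\alpha$ does not depend on $s$. If $S<\infty$, then $q_n\to Y^4$ and $Q_n\to0$ at the initial time. If $S=\infty$, then $q\to Y^4$ and $\alpha\to0$ as $s\to-\infty$, by \eqref{qbound} and \eqref{past}. In both cases
\[
\iint q\,\vartheta(I_\alpha)=\iint Y^4\vartheta(|Y|)=\iint I_\alpha^4\,\vartheta(I_\alpha).
\]
So $q-I_\alpha^4$ is constant on orbits and is orthogonal to all compactly supported functions of $I_\alpha$. The orbit average of a test function that is even in $Y$ depends only on $I_\alpha$. The lemma follows.
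\end{proof}

For $|Y|\le2R$ we have $\phi=1+o(1)$ and
\[
\bM^{-2}\zeta=\tfrac\kappa4(q_n-Y^4)+\kappa Y^2\re(\alpha_ne^{ix})+o(1).
\]
The first harmonic of $4H_\alpha^2$ is that of $-4Y^2\re(\alpha e^{ix})$. Hence Lemma \ref{lem-adia} gives, weakly in $s$,
\[
\bM^{-5/2}\int\chi_\rho\,\phi\,\zeta_1\;\rightharpoonup\;\frac\kappa{4\pi}\iint\chi(Y/R)\big(I_\alpha^4-4H_\alpha^2+|\alpha|^2\big)e^{-ix}\,dxdY .
\]
By \eqref{Iexp}, the expression in parentheses is $O((1+|Y|)^{-4})$, uniformly for $|\alpha|\le1$. By scaling and translation, the right side tends to $-\kappa\nu_{\rm I}|\alpha|^{3/2}\alpha$ as $R\to\infty$. The other term in \eqref{Pdot} contributes $O(R^{-1/2})$ to $P_n'$, by \eqref{Nbound}. Letting $n\to\infty$ and then $R\to\infty$, we obtain
\[
\mu\alpha''=\kappa\nu_{\rm I}|\alpha|^{3/2}\alpha .
\]

\subsection{Case II: the mean flow and the second harmonic}
Fix $R$. The first term in \eqref{Pdot} is now $O(\bM^{7/2})$, so
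\[
P_n'=i\bM^{-3}N_1(f_P)+o(1).
\]
By \eqref{E1}, the functions $\bM^{-2}(\tilde\psi,\bar u,\tilde\omega)$ have weak limits $(\Psi,U,\varpi)$, with $\varpi=\Delta\Psi-U'$. Moreover $\bM^{-2}y^{-2}\tilde\omega\,\mathbf 1_{|y|\ge\rho}$ converges weakly to $y^{-2}\varpi$, in $L^2$ locally in $s$. The vector field $y^2\na(f_Pe^{-ix})$ converges strongly in $L^2$. Put $\psi^0=\re(\alpha\phi e^{ix})$. Then \eqref{N1} and \eqref{E2} give
\begin{equation}\label{limII}
\mu\alpha''=\frac i\pi\iint\Big(\varpi\,\na^\perp\psi^0-K\psi^0\big(\na^\perp\Psi+(U,0)\big)\Big)\cdot\na\Big(\frac\phi be^{-ix}\Big).
\end{equation}
Only the harmonics $0$ and $2$ of the weak limits enter this integral. We identify them.

Test \eqref{mean} against $f\in C_c^\infty(\R\setminus\{0\})$. On the relevant set $y-r=\sigma/b+O(\bM^{9/5})$. Using both bounds in \eqref{E3}, we find
\[
2\pi\int\bar uf=-\frac12\iint f\frac Kb\sigma^2+o(\bM^2)=-\frac12\iint f\frac Kb\psi_a^2+o(\bM^2).
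\]
Thus
\[
U=-\tfrac14|\alpha|^2K\Theta,\qquad\langle\varpi\rangle=-U' .
\]
Next take $k=2$ in \eqref{test} and divide by $\bM^2$. The left side is $\bM\,\pa_s$ of a bounded function, so it tends to zero in distributions. The term $\bM^{-2}N_2(f)$ tends to $\frac i2\alpha^2\int K'\phi^2f$. Therefore
\begin{equation}\label{second}
\varpi_2+K\Psi_2=\tfrac14\alpha^2F,\qquad(L+3)\Psi_2=-\tfrac14\alpha^2F .
\end{equation}

By translation in $x$ and homogeneity, the right side of \eqref{limII} is $|\alpha|^2\alpha$ times its value at $\alpha=1$. Take $\alpha=1$. The functions $\langle\varpi\rangle$ and $\varpi_2$ are smooth and $O(y^2)$, so the integrations by parts below produce no terms at $y=0$. The first harmonic of
\[
\na^\perp\psi^0\cdot\na\varpi-\big(\na^\perp\Psi+(U,0)\big)\cdot\na(K\psi^0)
\]
is $\mathsf n(y)\sin x$, where
\[
\mathsf n=-\tfrac14\phi\big((K\Theta)''+K^2\Theta\big)+\tfrac12\phi\,\varpi_2'+\phi'\varpi_2+(K\phi)'\Psi_2+\tfrac12K\phi\,\Psi_2' .
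\]
So the right side of \eqref{limII} equals $-\int\mathsf n\,\phi/b$. Integrating by parts,
\[
\int\mathsf n\frac\phi b=-\frac14\int K\big(\Theta\Theta''+K\Theta^2\big)+\frac12\int F\Psi_2+\frac12\int\frac{b'}b\Theta\,(\varpi_2+K\Psi_2).
\]
Insert \eqref{second} and integrate by parts once more. This gives
\[
-8\int\mathsf n\frac\phi b=\int F(L+3)^{-1}F+\int K\Big(2\Theta\Theta''+\Big(\frac{b'}b\Theta^2\Big)'+2K\Theta^2\Big).
\]
The equations $\phi''=(1-K)\phi$ and $b''=-Kb$ imply
\[
2\Theta\Theta''+\Big(\frac{b'}b\Theta^2\Big)'=\Theta'^2+(4-3K)\Theta^2 .
\]
Comparing with \eqref{nuII}, we conclude that $\mu\alpha''=\nu_{\rm II}|\alpha|^2\alpha$. This completes the proof of Proposition \ref{prop-ode}.

\section{Proof of the main results}\label{s5}

\subsection{Instability associated with a multiple embedded eigenvalue}
\begin{proof}[Proof of Theorem \ref{thm1}]
We first solve the limit equation. It conserves energy and the angular momentum $\operatorname{Im}(\bar\alpha\alpha')$, and the latter is zero by the initial conditions. The solution is not identically zero, because $m(0)=1$ and $p\ne0$. Since $\nu>0$ by Lemmas \ref{lem-I} and \ref{lem-II}, the function $A=|\alpha|$ increases from $0$ and satisfies
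\begin{equation}\label{Aeq}
A'=\Big(\frac{\lambda^2|p|^2}{\mu^2}+\frac\nu{\gamma\mu}A^{2\gamma}\Big)^{1/2}\ge c_*m^\gamma,\qquad c_*=\min\Big\{\frac{|p|}\mu,\sqrt{\frac\nu{\gamma\mu}}\Big\}.
\end{equation}
Using \eqref{past} to control the distant past, we obtain
\begin{equation}\label{improve}
\lim_{n\to\infty}\frac1{M(t_n)}\int_0^{t_n}M^\gamma\,dt=\int_{-S}^0m^\gamma\,ds\le\frac1{c_*}.
\end{equation}

The constant $c_*$ does not depend on $C_0$. Choose $C_0=2/c_*$. We claim that there is $\delta_1\in(0,\delta_0]$ such that, for every $\ve$, \eqref{B1} holds as long as $M\le\delta_1$. If not, there is a sequence of solutions for which \eqref{B1} first becomes an equality at times $t_n$ with $M(t_n)\to0$. Then $\ve_n\to0$ and $S_n\ge C_0$. Now \eqref{improve} gives $C_0\le1/c_*$, a contradiction.

By \eqref{B1}, the time spent in a range $A\le M\le\min(2A,\delta_1)$ is at most $2C_0A^{1-\gamma}$. Summing over dyadic ranges,
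\begin{equation}\label{stay}
\big|\{t\ge0:\ A\le M(t)\le\delta_1\}\big|\lesssim A^{1-\gamma}.
\end{equation}
Since $M\ge\ve^{1/\gamma}$, the amplitude $|a|$ reaches $\delta_1$ in finite time.

For $\ve^{1/\gamma}<A\le\delta_1$, let $t_\ve(A)$ be the first time at which $|a|=A$. Fix $\Lambda>1$ and apply Proposition \ref{prop-ode} at the times $t_\ve(\Lambda\ve^{1/\gamma})$. Here $\lambda=\Lambda^{-\gamma}$, and $S>0$ because $|\alpha_n'|\lesssim1$. Also $A(0)=1$, so \eqref{Aeq} determines $S$. After rescaling, this says that
\[
\lim_{\ve\to0}\ve^{1-\frac1\gamma}\,t_\ve(\Lambda\ve^{1/\gamma})=\int_0^\Lambda\Big(\frac{|p|^2}{\mu^2}+\frac\nu{\gamma\mu}A^{2\gamma}\Big)^{-\frac12}dA .
\]
By \eqref{stay}, the further time needed to reach any fixed level $\delta'\le\delta_1$ is $O(\Lambda^{1-\gamma}\ve^{1/\gamma-1})$. Letting $\Lambda\to\infty$, we see that $t_\ve(\delta')$ obeys \eqref{time}.

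Finally, \eqref{E1} gives $\|V_2\|_{L^2}=c_\phi|a|+O(M^\gamma)$, with $c_\phi=\sqrt\pi\|\phi\|_{L^2}$. For small $\delta$, the time $T_\ve$ therefore lies between $t_\ve(\delta/2c_\phi)$ and $t_\ve(2\delta/c_\phi)$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Shift time so that $t_\ve(\delta_1)$ becomes $0$. The solutions are then defined on intervals that exhaust $(-\infty,0]$. By \eqref{stay} and \eqref{E1},
\[
\|\omega(t)\|_{L^2}+\|u(t)\|_{L^2}\lesssim M\lesssim(1+|t|)^{-\frac1{\gamma-1}} .
\]
By \eqref{E2}, $|\omega|\le w$ uniformly in $\ve$. Hence the velocities are locally equicontinuous in space and time. A subsequence converges locally uniformly to a weak solution with the same bounds and with $|a(0)|=\delta_1$.
\end{proof}

\subsection{Stability associated with a simple embedded eigenvalue}\label{s-stab}
\begin{proof}[Proof of Theorem \ref{thm2}]
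Now $b$ is odd and $K(0)>0$. The function $g$ is the same on both half-lines and is Lipschitz on $[0,\infty)$. So \eqref{rep} holds everywhere, with $\sigma\le B$. The identities of Section 3.1 and the inequality \eqref{coer} remain valid. Put $\mathcal D=\iint\Gamma$. The elementary inequality used for \eqref{out2} gives $\|\omega\|_{L^2}^2\lesssim\mathcal D$. By \eqref{area}, $\mathcal D=-\iint B\omega$. In particular $|\mathcal H|\le\mathcal E$.

\emph{Step 1: the odd part of the mean flow.} For $z>0$ let $\ell(z)=\iint_{|y|<z}\omega$. The function $b'$ is even and nonincreasing in $|y|$, and the flow preserves area. Therefore $\ell\ge0$. Moreover
\[
\int_0^\infty b\,\ell\,dz=\mathcal D,\qquad\ell(0)=0,\qquad\|\ell'\|_{L^2}^2\lesssim\mathcal D .
\]
Use Poincar\'e's inequality on $(0,z_0)$ and Nash's inequality on $(z_0,\infty)$, with $z_0=\mathcal D^{1/5}$:
\[
\|\ell\|_{L^2}^2\lesssim z_0^2\mathcal D+(\mathcal D/z_0)^{4/3}\mathcal D^{1/3}\lesssim\mathcal D^{7/5}.
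\]
The odd part $\bar u_{\rm o}$ of $\bar u$ equals $-\ell/4\pi$ on $(0,\infty)$. Hence $\|\bar u_{\rm o}\|_{L^2}^2\lesssim\mathcal D^{7/5}$.

\emph{Step 2: coercivity.} Let $\bar\psi$ be the odd function with $-\bar\psi'=\bar u-\bar u_{\rm o}$. Put
\[
\psi^\sharp=\psi+\bar\psi,\qquad X=\|\na\psi^\sharp\|_{L^2},\qquad\tilde X=\|\na(\psi^\sharp-\psi_a)\|_{L^2}.
\]
As in \eqref{H},
\[
\mathcal H=\iint(\Gamma+\psi^\sharp\omega)+\tfrac12X^2-\pi\|\bar u_{\rm o}\|_{L^2}^2 .
\]
Assume that $X$ and $\mathcal D$ are small, so that $|\psi^\sharp|\lesssim1+|y|^{1/2}$. Among all $\sigma\le B$, the integral
\[
\Gamma+\psi^\sharp\omega=\int_0^\sigma(\tau-\psi^\sharp)\,g(B-\tau)\,d\tau
\]
is smallest at $\sigma=\min(\psi^\sharp,B)$. Extending $g$ by the constant $K(0)$ to negative arguments, we find
\[
\Gamma+\psi^\sharp\omega\ge-\tfrac12K(\psi^\sharp)^2+\tfrac12K(0)(\psi^\sharp-B)_+^2-w|\psi^\sharp|^3 .
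\]
Since $\bar\psi$ is odd, Hardy's inequality gives
\[
\int(\bar\psi'^2-K\bar\psi^2)=\int b^2\big((\bar\psi/b)'\big)^2\gtrsim\int\bar\psi'^2 .
\]
With \eqref{coer}, this shows that $X^2-\iint K(\psi^\sharp)^2\gtrsim\tilde X^2$. Restricting to $|y|\le|a|^{1/2}$, we also have
\[
\iint(\psi^\sharp-B)_+^2\ge c|a|^{5/2}-C|a|^{1/2}\tilde X^2 .
\]
Finally, $\iint w|\psi^\sharp|^3\lesssim X^3$ and $X\approx|a|+\tilde X$. Collecting these bounds,
\[
X^{5/2}\lesssim|\mathcal H|+\mathcal D^{7/5}.
\]

\emph{Step 3: conclusion.} By \eqref{H} and Step 1, $\mathcal D\lesssim|\mathcal H|+X^2+\mathcal D^{7/5}$. Hence $\mathcal D\lesssim|\mathcal H|+X^2$. Since $\frac{14}5>\frac52$, Step 2 then gives $X^{5/2}\lesssim|\mathcal H|$. Thus $\mathcal D+\|u\|_{L^2}^2\lesssim\mathcal E^{4/5}$ as long as $X$ and $\mathcal D$ are small. By continuity this holds for all time.
\end{proof}

\appendix
\section{Examples}\label{app}
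Let $b_0$ be the odd entire function with
\[
b_0'(y)=\tfrac12\big(1+(1+y^2)e^{-y^2}\big),\qquad\text{so that}\qquad b_0''(y)=-y^3e^{-y^2}.
\]
The potential $-b_0''/b_0$ is nonnegative and not identically zero. Hence $-\pa_y^2+b_0''/b_0$ has a negative eigenvalue $-k_*^2$. The profile $b(y)=k_*b_0(y/k_*)$ satisfies Assumption \ref{ass} and \eqref{mult}, and belongs to Case I. The same construction with $b_0''=-\frac12y^5e^{-y^2}$ and $b_0'(0)=1$ gives a profile in Case II.

The flow in the appendix of \cite{LRWZ} is odd, and its second derivative is
\[
-\frac{2N}{\gamma_0}\,y\Big(e^{-y^2/\gamma_0^2}-e^{-y^2/(\gamma_0\gamma_1)^2}\Big),\qquad N,\gamma_0>0,\quad0<\gamma_1<1 .
\]
This function is negative for $y>0$ and vanishes to exactly third order at $0$. With $N$ chosen as in that paper, so that $0$ is an embedded eigenvalue, the flow belongs to Case I. It is therefore nonlinearly unstable, with escape time of order $\ve^{-3/7}$.

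\end{document}
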